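\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bk}{\Bbbk}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\gB}{\mathbf{B}}
\newcommand{\gK}{\mathbf{K}}
\newcommand{\gM}{\mathbf{M}}
\newcommand{\gQ}{\mathbf{Q}}
\newcommand{\gR}{\mathbf{R}}
\newcommand{\gS}{\mathbf{S}}
\newcommand{\gX}{\mathbf{X}}
\newcommand{\gY}{\mathbf{Y}}
\newcommand{\gr}{\mathbf{r}}
\newcommand{\grr}{\operatorname{gr}}
\newcommand{\Cobar}{\operatorname{Cobar}}

\title{The optimal slope of homological stability for $E_2$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

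\begin{document}

\begin{abstract}
We give a necessary and sufficient form of the generic homological stability theorem of Galatius, Kupers, and Randal-Williams, valid over any commutative ring. Stability of slope $\frac{m-1}{m}$ is equivalent to the vanishing of an explicit finite list of homology groups, it holds with an explicit offset, and no other number less than $1$ is an optimal slope. We assume a finite generation condition, and show that it cannot be removed. In particular, Randal-Williams' quantisation of vanishing lines holds integrally and in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $G_n$ be the automorphism group of the $n$th power of an object $\sigma$ in a braided monoidal groupoid, and let $\bk$ be a non-zero commutative ring. The generic homological stability theorem of Galatius, Kupers, and Randal-Williams \cite[Theorem 18.1]{GKRW} has as its main hypothesis the \emph{standard connectivity estimate}. It concludes that $H_d(G_n,G_{n-1};\bk)=0$ for $d<\frac12 n$, and that this improves to $d<\frac23 n$ if $H_1(G_2,G_1;\bk)=0$.

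These are sufficient conditions, and they leave open what the true stable range of a given family is. In this paper we determine it up to an explicit additive constant, for all slopes less than $1$ and all coefficient rings.

\subsection{A criterion for homological stability}

As in \cite{GKRW}, we study the graded $E_2$-algebra $\gR=\bigoplus_n C_*(G_n;\bk)$. We write $H_{n,d}$ for homology in rank $n$ and degree $d$. The cofibre $\gR/\sigma$ of multiplication by $\sigma \in H_{1,0}(\gR)$ has $H_{n,d}(\gR/\sigma)=H_d(G_n,G_{n-1};\bk)$ for $n \geq 1$. A graded object has a \emph{vanishing line of slope $\lambda$} if for some constant $c$ its homology vanishes for $d<\lambda n+c$.

\begin{definition}
A unital graded $E_2$-algebra $\gR$ over $\bk$ is \emph{connected} if $H_{n,d}(\gR)=0$ for $n<0$ or $d<0$, and $H_{0,0}(\gR)=\bk$. It then has a canonical augmentation. It is \emph{standard} if in addition $H_{n,d}(\bk\otimes_\gR\bk)=0$ for $d<n$. In this case we write
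\[\Delta_n=H_{n,n}(\bk\otimes_\gR\bk),\]
which for $n\geq1$ is the $E_1$-homology group $H^{E_1}_{n,n-1}(\gR)$.
\end{definition}

The algebras in \cite[Theorems 18.1 and 18.3]{GKRW} are standard and have $H_{*,0}(\gR)=\bk[\sigma]$. For a family of groups, $\Delta_n$ is the module of $G_n$-coinvariants of the $E_1$-Steinberg module. By the bar spectral sequence, the $\Delta_n$ are finitely generated whenever $\bk$ is Noetherian and each $H_{n,d}(\gR)$ is finitely generated.

\begin{theorem}\label{thm:criterion}
Let $\gR$ be a standard $E_2$-algebra with $H_{*,0}(\gR)=\bk[\sigma]$, where $|\sigma|=(1,0)$, and let $m\geq2$. Suppose that $\Delta_n$ is generated by $a_n<\infty$ elements for $2\leq n<m$, and set $h=a_2+\dots+a_{m-1}$. The following are equivalent:
\begin{enumerate}[(i)]
\item for some $s\geq1$ we have $H_{n,n-s}(\gR/\sigma)=0$ for all $n\leq(m-1)s$;
\item $\gR/\sigma$ has a vanishing line of some slope greater than $\frac{m-2}{m-1}$;
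\item $H_{n,d}(\gR/\sigma)=0$ for $d<\frac{m-1}{m}n-\frac43h$.
\end{enumerate}
If (i) holds for some $s$, then it holds for every $s>\frac43mh$. If it holds for $s=1$, then $\Delta_n=0$ for $2\leq n<m$, so no finiteness assumption is needed and one may take $h=0$.
\end{theorem}

The two statements of \cite[Theorem 18.1]{GKRW} are the cases $(m,s)=(2,1)$ and $(m,s)=(3,1)$, with the same ranges. In general, whether slope $\frac{m-1}{m}$ stability holds is decided by a finite list of homology groups that is specified in advance. The resulting range is sharp along every diagonal $d=n-s$, in the following sense.

\begin{corollary}\label{cor:sharp}
Let $\gR$ be standard with $H_{*,0}(\gR)=\bk[\sigma]$ and all $\Delta_n$ finitely generated. Then either $\gR/\sigma$ has vanishing lines of all slopes less than $1$, or there is an integer $m\geq2$ with the following property. For every $s\geq1$, the least $n$ with $H_{n,n-s}(\gR/\sigma)\neq0$ exists and satisfies
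\[m\left(s-\tfrac43h\right)\leq n\leq ms,\]
where $h$ is as in Theorem \ref{thm:criterion}. The optimal slope is then $\frac{m-1}{m}$. If $\bQ\subset\bk$, then $m$ is odd.
\end{corollary}

\subsection{Finite modules}

Higher-order stability concerns iterated cofibres such as $\gR/(\sigma,\varphi)$, so it is natural to consider any \emph{finite} $\gR$-module $\gM$, that is, one built from finitely many cells $\Sigma^{a,b}\gR$. We set
\[\mu(\gM)=\sup\{x\geq1 \mid \gM\text{ has a vanishing line of slope }1-\tfrac1x\}\in[1,\infty].\]

\begin{definition}
An integer $j\geq1$ is \emph{critical} for a standard $E_2$-algebra $\gR$ if either
\begin{enumerate}[(i)]
\item $\Delta_j\neq0$, and $j$ is odd or $2$ is not a unit in $\bk$, or
\item $j=pi$, where $p$ is an odd prime which is not a unit in $\bk$, and $\Delta_{2i}\neq0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:modules}
Let $\gR$ be a standard $E_2$-algebra, $m\geq2$, and $\lambda=\frac{m-1}{m}$. Suppose that $\Delta_n$ is generated by $a_n<\infty$ elements for $1\leq n<m$. Let $\gM$ be a finite $\gR$-module whose cells $(a,b)$ satisfy $b\geq\lambda a+c$. If $\mu(\gM)>j$ for every critical $j<m$, then
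\[H_{n,d}(\gM)=0\quad\text{for}\quad d<\lambda n+c-\tfrac43(a_1+\dots+a_{m-1}).\]
If $H_{1,0}(\gR)$ is free on $\sigma$ and $\gM=\gR/\sigma$, then we may take $c=0$ and omit $a_1$. If $3$ is a unit in $\bk$, then $\frac43$ may be replaced by $1$.
\end{theorem}

In Section \ref{sec:examples} we show that the constant $\frac43$ in Theorem \ref{thm:modules} is optimal. We also show that all of these results fail without finite generation.

\subsection{Relation to earlier work}

The case $h=0$ of Theorem \ref{thm:criterion} is essentially known. A criterion of this kind was proved by Kupers--Miller--Patzt \cite[Proposition 5.1]{KMP} for $E_3$-algebras with $2$ inverted. Jansen--Miller \cite{JM} removed these restrictions for slope $1$, and remarked that their method applies to the smaller slopes.

The closest work is that of Randal-Williams \cite{RW}. Over a field of positive characteristic he constructs Smith--Toda complexes of $\gR$-modules, and deduces that $\mu(\gM)$ is an integer or infinite. He calls this \emph{quantisation of vanishing lines}. The Hopf algebra $\bigoplus_n\Delta_n$ and its role are also due to him, and Wang \cite{Wang} has used it to find the optimal slope in several examples. His existence theorem for Smith--Toda complexes is false over $\bQ$, by an example of Burklund explained in \cite{RW}. Theorem \ref{thm:modules} shows that quantisation nevertheless holds over $\bQ$, over $\bZ$, and over every other ring, and makes it effective.

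Ma \cite{Ma1,Ma2} has proved extrapolation theorems for Hurwitz spaces and braided vector spaces, by which finite computations give slopes converging to the optimal one. Proposition \ref{prop:super} is an analogue in our setting. Its proof is closer to the argument of Hopkins--Palmieri--Smith \cite{HPS} that vanishing lines are generic. Combined with quantisation it gives the exact slope.

We do not construct higher-order stabilisation maps in characteristic zero, and we say nothing about slopes $\lambda\geq1$.

\subsection{Guide for the reader}

Section \ref{sec:cells} collects what we need from \cite{GKRW}. In Section \ref{sec:extrapolation} we show that the condition $\mu(\gM)>j$ is always witnessed by finitely many homology groups. In Section \ref{sec:fields} we treat fields of characteristic $p$ by the method of \cite{RW}, with an offset bounded independently of $p$. These two facts allow us, in Section \ref{sec:rings}, to deduce the general case by reduction modulo $p$. Section \ref{sec:application} contains the applications to homological stability.

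\section{Cells and vanishing lines}\label{sec:cells}

We work with $\bZ$-graded objects in the derived $\infty$-category of $\bk$, and all tensor products are derived. Results of \cite{GKRW} about non-unital algebras are applied to augmentation ideals. An object is \emph{bounded below} if its homology is supported in a quadrant $n\geq n_0$, $d\geq d_0$. We write
\[e_\lambda(\gX)=\inf\{d-\lambda n\mid H_{n,d}(\gX)\neq0\},\]
and for an element $x$ of bidegree $(n,d)$ we write $e_\lambda(x)=d-\lambda n$.

Left modules over an $E_2$-algebra $\gR$ form a monoidal category with unit $\gR$ \cite[Section 5.1.4]{Lurie}. A finite module $\gM$ with cells $(a,b)$ has a dual $\gM^\vee$ with cells $(-a,-b)$. We shall often use the following consequence of the skeletal filtration, and its mirror image:
\begin{equation}\label{eq:cells}
H_{n,d}(\gX\otimes_\gR\gY)\neq0\ \Longrightarrow\ H_{n-a,d-b}(\gX)\neq0\text{ for some cell $(a,b)$ of $\gY$}.
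\end{equation}

\subsection{Results on cells}\label{sec:recall}

Let $\gR\to\gS$ be a map of connected $E_2$-algebras, and let $\rho$ be a function of the rank.
\begin{enumerate}[(a)]
\item A bounded below $\gR$-module $\gX$ with $H_{n,d}(\bk\otimes_\gR\gX)=0$ for $d<\rho(n)$ is equivalent to a CW module whose cells satisfy $b\geq\rho(a)$. If $H^{E_2}_{n,d}(\gS,\gR)=0$ for $d<\rho(n)$, then up to equivalence $\gS$ is obtained from $\gR$ by attaching $E_2$-cells with $b\geq\rho(a)$ \cite[Theorem 11.21]{GKRW}.
\item $\gR$ is standard if and only if $H^{E_2}_{n,d}(\gR)=0$ for $d<n-1$ \cite[Theorems 13.7, 14.4, and 14.6]{GKRW}.
\item Suppose that $\gR$ is standard, $0\leq\lambda\leq1$, and $H^{E_2}_{n,d}(\gS,\gR)=0$ for $d<\lambda n$. Then the cofibre of $\gR\to\gS$ has no $\gR$-module homology for $d<\lambda n$, so by (a) it has $\gR$-module cells only for $b\geq\lambda a$ \cite[Theorem 15.9]{GKRW}.
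\item The skeletal filtration of a CW $E_2$-algebra has as associated graded the free $E_2$-algebra on its cells \cite[Theorem 6.14]{GKRW}.
\end{enumerate}

Suppose that $\gR$ has finitely many $E_2$-cells, none of bidegree $(0,0)$. By (d), in each rank $\gR$, $\bk\otimes_\gR\bk$, and all finite $\gR$-modules are equivalent to bounded below complexes of finitely generated free $\bk$-modules. The lowest homology group of such a complex is finitely generated and commutes with base change.

\subsection{The bar construction}

Let $\gR$ be standard and write $\gB=\bk\otimes_\gR\bk$.

\begin{lemma}\label{lem:bar}
Let $\gX$ be a bounded below $\gR$-module such that $H_{n,d}(\gX)=0$ whenever $n\leq N$ and $d<n-s$. Then $\bk\otimes_\gR\gX$ has the same property.
\end{lemma}

\begin{proof}
Filter $\gX$ by its Postnikov tower and by rank. On each layer $L$ the algebra $\gR$ acts through $\bk$, so $\bk\otimes_\gR L\simeq\gB\otimes_\bk L$. The homology of $\gB$ lies in bidegrees $d\geq n\geq0$, so the claim holds for the layers. Only finitely many layers contribute to a given bidegree.
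\end{proof}

The multiplication $\gR\otimes\gR\to\gR$ is a map of $E_1$-algebras, so $\gB$ is an algebra whose product is a map of coalgebras. In particular $\Delta=\bigoplus_n\Delta_n$ is a connected graded algebra.

\begin{lemma}\label{lem:indec}
For $n\geq1$, the group $H^{E_2}_{n,n-1}(\gR)$ is naturally the module of indecomposables of the algebra $\Delta$ in rank $n$.
\end{lemma}

\begin{proof}
By \cite[Theorem 13.7]{GKRW} this group is $H_{n,n+1}(\bk\otimes_\gB\bk)$. In rank $n$ the bar spectral sequence has $E^1_{p,q}=H_{n,q}(\tilde\gB^{\otimes p})$, where $\tilde\gB$ is the augmentation ideal. This vanishes if $p=0$ or $q<n$. In total degree $n+1$ we are therefore left with the cokernel of the product map $E^1_{2,n}\to E^1_{1,n}=\Delta_n$.
\end{proof}

\section{Extrapolating vanishing lines}\label{sec:extrapolation}

In this section $\gR$ is a standard $E_2$-algebra over any commutative ring, and we make no finiteness assumption on it. For a finite $\gR$-module $\gM$ and $s\geq0$ we set
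\[t_s=t_s(\gM)=\inf\{n\mid H_{n,d}(\gM)\neq0\text{ for some }d\leq n-s\}\in\bZ\cup\{\infty\}.\]
This is non-decreasing in $s$. After desuspending $\gM$ we may arrange that its cells satisfy $b\leq a\leq A$ for some integer $A$. For $\gR/\sigma$ this holds with $A=1$.

\begin{proposition}\label{prop:super}
If the cells of $\gM$ satisfy $b\leq a\leq A$, then $t_{s+s'}\geq t_s+t_{s'}-A$ for all $s,s'\geq0$, and
\[\mu(\gM)=\lim_{s\to\infty}\frac{t_s}{s}=\sup_{s\geq1}\frac{t_s-A}{s}.\]
\end{proposition}

\begin{proof}
Write $N=t_s$. The inequality follows from monotonicity if $N\leq A$ or $N=\infty$, so we suppose that $A<N<\infty$.

Let $\gM_{\geq N}$ be the submodule consisting of the ranks $\geq N$, with quotient $\gM_{<N}$. The homology of $\gM_{<N}$ lies in $d\geq n-s+1$, and by Lemma \ref{lem:bar} so does that of $\bk\otimes_\gR\gM_{<N}$. As $\bk\otimes_\gR\gM$ vanishes in ranks $\geq N$, the homology of $\bk\otimes_\gR\gM_{\geq N}$ lies in $n\geq N$ and $d\geq n-s$. By Section \ref{sec:recall} (a), the module $\gY=\gM^\vee\otimes_\gR\gM_{\geq N}$ then has a CW structure whose cells satisfy
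\begin{equation}\label{eq:Y}
a\geq N-A,\qquad a-b\leq s.
\end{equation}

Let $\phi\colon\gY\to\gR$ be adjoint to the inclusion $\gM_{\geq N}\to\gM$. By the triangle identity this inclusion factors as
\[\gM_{\geq N}\longrightarrow\gM\otimes_\gR\gY\xrightarrow{\ \gM\otimes\phi\ }\gM.\]
Hence $\gM\otimes\phi$ is surjective on homology in ranks $\geq N$.

Suppose that $H_{n,d}(\gM)\neq0$ with $n-d\geq s+s'$. Then $n\geq N$, so by \eqref{eq:cells} there is a cell $(a,b)$ of $\gY$ with $H_{n-a,d-b}(\gM)\neq0$. By \eqref{eq:Y} we have $(n-a)-(d-b)\geq s'$, and so $t_{s'}\leq n-a\leq n-N+A$. This proves the inequality.

The sequence $t_s-A$ is thus superadditive, and Fekete's lemma identifies the limit with the supremum. Finally, $d-(1-\frac1x)n=\frac nx-(n-d)$. As $\gM$ is bounded below, it has a vanishing line of slope $1-\frac1x$ if and only if $t_s-xs$ is bounded below. Hence the limit is $\mu(\gM)$.
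\end{proof}

For $\gR/\sigma$ the supremum is never attained at a finite value. This is what gives the sharp bound $n\leq(m-1)s$ in Theorem \ref{thm:criterion}.

\begin{proposition}\label{prop:strict}
Suppose that $H_{1,0}(\gR)$ is generated by $\sigma$, and let $\gM=\gR/\sigma$. If $s\geq1$ and $t_s<\infty$, then $H_{t_s,t_s-s}(\gM)\neq0$ and $\mu(\gM)>\frac{t_s-1}{s}$.
\end{proposition}

\begin{proof}
As $H_{1,0}(\gM)=0$ we have $t_1\geq2$. Proposition \ref{prop:super} then gives $t_{s+1}>t_s$, which implies the first claim.

Write $N=t_s$, and suppose for a contradiction that $\mu(\gM)=\frac{N-1}{s}$. Proposition \ref{prop:super} forces $t_{js}=j(N-1)+1$ for all $j\geq1$, and by the first claim the groups
\[C_j=H_{t_{js},\,t_{js}-js}(\gM)\]
are non-zero.

Let $\phi\colon\gY\to\gR$ be as in the previous proof. By \eqref{eq:Y}, the $(N-1-s)$-skeleton $\gY_0$ of $\gY$ is free on cells of bidegree $(N-1,N-1-s)$. On each of these cells $\phi$ is given by a class $y\in H_{N-1,N-1-s}(\gR)$. The group $H_{N-1,N-1-s}(\gM)$ vanishes because $N-1<t_s$, so each $y$ is a multiple of $\sigma$.

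We claim that $\gM\otimes_\gR(\gY/\gY_0)$ has no homology in the bidegree of $C_{j+1}$. Otherwise \eqref{eq:cells} gives $H_{n',d'}(\gM)\neq0$ with
\[n'=t_{js}+(N-1-a)\leq t_{js},\qquad n'-d'=js+(s-a+b)\geq js\]
for some cell $(a,b)$ not in $\gY_0$. One of these two inequalities is then strict. This contradicts either the definition of $t_{js}$ or the inequality $t_{js+1}>t_{js}$.

It follows that $\gM\otimes_\gR\gY_0\to\gM$ surjects onto $C_{j+1}$. On the summand corresponding to $y$ this map induces multiplication by $\pm y$, so $C_{j+1}\subset\sum_y y\cdot C_j$. Thus $C_3\subset\sigma^2\cdot H_{*,*}(\gM)$. But $H_{*,*}(\gM)$ is an extension of two modules annihilated by $\sigma$, so $C_3=0$, a contradiction.
\end{proof}

\section{Fields of positive characteristic}\label{sec:fields}

The goal of this section is the following special case of Theorem \ref{thm:modules}.

\begin{proposition}\label{prop:field}
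Theorem \ref{thm:modules} holds if $\bk$ is a field of characteristic $p>0$ and all $\Delta_n$ are finite-dimensional.
\end{proposition}

We keep these assumptions throughout the section. Lemmas \ref{lem:cobar} and \ref{lem:ST} are versions of results of \cite{RW}, and the use of $p$th powers in the second goes back to Hopkins--Smith \cite{HS}. We include proofs because we need to know the resulting modules precisely.

\subsection{Passing to the Hopf algebra}

Over a field, $H_{*,*}(\gB)$ is a connected Hopf algebra, and projection to the diagonal is a surjection of Hopf algebras $H_{*,*}(\gB)\to\Delta$. Let $\gr=\Cobar(\Delta)$, graded so that $\Delta_n$ contributes generators of bidegree $(n,n-1)$. The cobar construction of a Hopf algebra is an $E_2$-algebra \cite{Kadeishvili}.

\begin{lemma}\label{lem:cobar}
There is a map of $E_1$-algebras $\gR\to\gr$ such that $e_\lambda(\gr\otimes_\gR\gM)=e_\lambda(\gM)$ for all bounded below $\gR$-modules $\gM$ and all $0\leq\lambda\leq1$.
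\end{lemma}

\begin{proof}
As an $E_1$-algebra, $\gR$ has a minimal model $(T(V),\partial)$. Here $V$ is the desuspension of the reduced homology of $\gB$, the differential is decomposable, and its quadratic part is the reduced coproduct. Write $V=V^0\oplus V^+$, with $V^0$ in bidegrees $d=n-1$ and $V^+$ in bidegrees $d\geq n$.

A word of length $\ell$ in $V^0$ has $d=n-\ell$. It follows that $\partial$ preserves the ideal generated by $V^+$, and that the induced differential on $T(V^0)$ is quadratic. The quotient is therefore $\gr$, which defines the map.

The object $\gr\otimes_\gR\bk$ is modelled by a twisted tensor product $T(V^0)\otimes H_{*,*}(\gB)$. Filtering by word length, which is bounded in each rank, gives a spectral sequence
\[\operatorname{Cotor}_\Delta(\bk,H_{*,*}(\gB))\Longrightarrow H_{*,*}(\gr\otimes_\gR\bk).\]
By \cite[Theorem 4.7]{MM}, $H_{*,*}(\gB)$ is a cofree $\Delta$-comodule. The left side is thus its subspace of comodule primitives, which meets the diagonal only in the unit. Also $H_{0,1}(\gB)=0$, as $\gR$ is connected. Hence the cofibre $\gQ$ of $\gR\to\gr$ has a CW structure as a right $\gR$-module whose cells satisfy $b\geq a+1$, $a\geq0$, and $b\geq2$.

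Now consider the cofibre sequence $\gM\to\gr\otimes_\gR\gM\to\gQ\otimes_\gR\gM$. By \eqref{eq:cells} it gives $e_\lambda(\gr\otimes_\gR\gM)\geq e_\lambda(\gM)$. If this inequality were strict, we could choose $(n,d)$ with $H_{n,d}(\gM)\neq0$ and $d-\lambda n<e_\lambda(\gr\otimes_\gR\gM)$, with $d$ minimal. Then $H_{n,d+1}(\gQ\otimes_\gR\gM)\neq0$, so $H_{n-a,d+1-b}(\gM)\neq0$ for some cell $(a,b)$ of $\gQ$. This bidegree has smaller degree and no larger value of $d-\lambda n$, which contradicts minimality.
\end{proof}

\subsection{Smith--Toda complexes}

Filter $\Delta$ by the powers of its augmentation ideal. This induces a multiplicative descending filtration of $\gr$, with $\grr\gr=\Cobar(\grr\Delta)$. In rank $n$ the filtration degree $f$ lies between $0$ and $n$.

The Hopf algebra $\grr\Delta$ is primitively generated, so it is the restricted enveloping algebra of its primitives and has a Poincar\'e--Birkhoff--Witt basis \cite[Section 6]{MM}. Choose a homogeneous basis of the primitives. Multiplication then identifies $\grr\Delta$, as a coalgebra, with a tensor product having one factor for each basis element $x$. If $x$ has rank $w$, then its factor and the cohomology of that factor are as follows.
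\begin{enumerate}[(I)]
\item If $p=2$ or $w$ is odd, the factor has basis $1,x$. Its cohomology is polynomial on a class of bidegree $(w,w-1)$.
\item Otherwise the factor has basis $1,x,\dots,x^{p-1}$. Its cohomology is exterior on a class of bidegree $(w,w-1)$, tensored with polynomial on a class of bidegree $(pw,pw-2)$.
\end{enumerate}
Let $P$ be the homology of $\grr\gr$, which is the tensor product of these algebras.

Every generator of $P$ has slope $\frac dn=1-\frac1j$ for some integer $j\geq1$, and there are finitely many for each $j$. For a polynomial generator $j$ is critical, and the degree $d$ is even unless $p=2$. Let $z_1,\dots,z_q$ be the polynomial generators of slope less than $\lambda=\frac{m-1}{m}$. We order them by increasing slope, and among those of equal slope by decreasing $\frac fn$.

\begin{lemma}\label{lem:ST}
There are integers $N_i\geq1$ and finite filtered right $\gr$-modules $\gK_0=\gr,\gK_1,\dots,\gK_q$ with the following property. The module $\gK_i$ is the cone of an endomorphism $\alpha_i$ of $\gK_{i-1}$ having the bidegree of $z_i^{N_i}$, and
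\[H(\grr\gK_i)\cong P/(z_1^{N_1},\dots,z_i^{N_i}).\]
If $\Delta_1$ is one-dimensional, then we may take $N_1=1$ and $\gK_1=\gr/\sigma$.
\end{lemma}

\begin{proof}
Suppose that $\gK=\gK_{i-1}$ has been constructed as a finite semi-free filtered module. Let $z=z_i$ have tridegree $(n,d,f)$ and slope $\nu$. The filtered differential graded algebra $\operatorname{End}_\gr(\gK)$ has a finite filtration in each rank. It therefore has a convergent multiplicative spectral sequence, with
\[E^1=H(\operatorname{End}_{\grr\gr}(\grr\gK)),\]
in which $d^r$ raises the filtration degree by $r$. As $\grr\gr$ is an $E_2$-algebra, $P$ maps to the graded centre of $E^1$, and the resulting action on $H(\grr\gK)$ is the module structure.

\vspace{1ex}
\noindent\textbf{Claim.} \emph{There is a $C \geq 0$ such that, for all $N$, the part of $E^1$ of bidegree $(Nn,Nd-1)$ lies in filtration degrees $\leq Nf+C$.}

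\begin{proof}[Proof of claim]
The object $\operatorname{End}_{\grr\gr}(\grr\gK)$ is a finite extension of shifts of $\grr\gK$. So a non-zero class has, up to a bounded error, the tridegree of a non-zero monomial $u$ in $P/(z_1^{N_1},\dots,z_{i-1}^{N_{i-1}})$. For the bidegrees in question, $e_\nu(u)$ is bounded above independently of $N$.

Write $u=u'u''$, where $u''$ collects the $z_l$ with $l\geq i$ and slope $\nu$. The generators of slope $\leq\nu$ which can occur in $u'$ are finite in number and have bounded exponents. All its other generators have slope at least some fixed $\nu'>\nu$. Hence the rank of $u'$ is bounded, and so is its filtration degree. By our choice of ordering, the filtration degree of $u''$ is at most $\frac fn$ times its rank, and this rank is at most $Nn$ plus a constant.
\end{proof}

If $z^N$ survives to $E^r$, then it is central there, so $d^r(z^{pN})=pz^{(p-1)N}d^r(z^N)=0$. Thus $z^{p^C}$ survives to $E^{C+1}$, and by the claim it is a permanent cycle. We set $N_i=p^C$ and let $\alpha_i$ be a filtered cycle whose leading term represents $z^{N_i}$. Multiplication by $z^{N_i}$ is injective on $H(\grr\gK)$, so the cone of $\alpha_i$ has the required homology.

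If $\Delta_1$ is one-dimensional, then $z_1=\sigma$ is the only generator of slope $0$, and it is already a cycle in $\gr$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:field}}

Write $e=e_\lambda$ and $\gX_i=\gK_i\otimes_\gR\gM$, so that $e(\gX_0)=e(\gM)$ by Lemma \ref{lem:cobar}. By hypothesis and that lemma, $\gX_0$ has a vanishing line whose slope exceeds that of every $z_i$. Each $\gX_i$ is a finite extension of shifts of $\gX_0$, so it has such a line too. Hence $\alpha_i$ acts locally nilpotently on $H_{*,*}(\gX_{i-1})$.

Let $x\in H_{*,*}(\gX_{i-1})$ be non-zero, and let $\alpha_i^lx$ be its last non-zero iterate. As $e(z_i)<0$, we have $e(\alpha_i^lx)\leq e(x)$. The long exact sequence lifts $\alpha_i^lx$ to a non-zero class in $H_{*,*}(\gX_i)$, of bidegree $|\alpha_i^lx|+|\alpha_i|+(0,1)$. Therefore
\begin{equation}\label{eq:step}
e(\gX_{i-1})\geq e(\gX_i)-N_ie(z_i)-1.
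\end{equation}
On the other hand, let $\gamma$ run over the exterior generators of $P$ with $e(\gamma)<0$. By \eqref{eq:cells} and Lemma \ref{lem:ST},
\[e(\gX_q)\geq c+e(\grr\gK_q)=c+\sum_i(N_i-1)e(z_i)+\sum_\gamma e(\gamma).\]
When we combine these inequalities the exponents $N_i$ cancel, leaving
\begin{equation}\label{eq:loss}
e(\gM)\geq c-\sum_i\big(e(z_i)+1\big)+\sum_\gamma e(\gamma).
\end{equation}

It remains to bound the amount subtracted in \eqref{eq:loss} on account of a basis primitive $x$ of rank $w$. It is zero if $w\geq m$, so we suppose that $w<m$.
\begin{itemize}
\item In case (I) it is $\frac wm<1$.
\item In case (II) with $pw\geq2m$ it is $1-\frac wm<1$.
\item In case (II) with $pw<2m$ it is $(1-\frac wm)+(\frac{pw}{m}-1)<\frac{2(p-1)}{p}$. For $p=3$ this bound is $\frac43$. For $p\geq5$ it is less than $2$, and both $x$ and $x^2$ are basis elements of $\grr\Delta$ of rank less than $m$.
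\end{itemize}
The total is therefore at most $\frac43\sum_{n=1}^{m-1}\dim\Delta_n$, and the factor $\frac43$ is needed only when $p=3$.

Finally, suppose that $\gM=\gR/\sigma$. As $H_{*,*}(\gr)$ is graded-commutative, $\gr\otimes_\gR\gM$ and $\gK_1=\gr/\sigma$ have isomorphic homology. We run the same argument with $\gX_i=\gK_i$ for $1\leq i\leq q$, using \eqref{eq:step} only for $i\geq2$. As $N_1=1$, this gives \eqref{eq:loss} with $c=0$ and without the term $i=1$, so $a_1$ may be omitted. \qed

\section{General coefficient rings}\label{sec:rings}

In this section we prove Theorem \ref{thm:modules}, by three reductions which end at Proposition \ref{prop:field}.

We may take the $a_n$ to be minimal. The general statement is invariant under suspension, so we may assume that the cells of $\gM$ satisfy $b\leq a\leq A$, as those of $\gR/\sigma$ already do. Let $j$ be the largest critical integer less than $m$. If there is none, all conditions involving $j$ below are to be omitted. By Proposition \ref{prop:super}, the hypothesis $\mu(\gM)>j$ is equivalent to the existence of an $s\geq1$ such that
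\begin{equation}\label{eq:certificate}
H_{n,d}(\gM)=0\quad\text{for all }n\leq js+A\text{ and }d\leq n-s.
\end{equation}
As $\gM$ is bounded below, this concerns finitely many groups. In the case $\gM=\gR/\sigma$ we always use $\sigma$ as the generator of $\Delta_1=H_{1,0}(\gR)$, and all the approximations to $\gM$ below are taken to be cofibres of $\sigma$.

\vspace{1ex}
\noindent\textbf{Reduction 1.} \emph{We may assume that $\gR$ has finitely many $E_2$-cells, all with $b\geq a-1$ and none of bidegree $(0,0)$.}
\vspace{1ex}

By Section \ref{sec:recall} (a) and (b), $\gR$ has a CW structure with cells of this kind. The groups $H^{E_2}_{n,n-1}(\gR)$ with $n<m$ are finitely generated by Lemma \ref{lem:indec}, so some finite subcomplex $\gR'$ surjects onto them. Then $H^{E_2}_{n,d}(\gR,\gR')$ vanishes for $d<n-1$, for $d=n-1$ when $n<m$, and for $(n,d)=(0,0)$. We may therefore build $\gR$ from $\gR'$ using cells which satisfy
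\[b\geq a-1,\qquad b\geq\lambda a,\qquad b\geq1.\]

Let $\{\gR_\alpha\}$ be the directed system of finite subcomplexes of this new cell structure which contain $\gR'$. These are standard, and their colimit is $\gR$. Let $\gS$ be either $\gR$ or some $\gR_\beta$ containing $\gR_\alpha$. The map $\gR_\alpha\to\gS$ is surjective on $H_{*,0}$, so by Section \ref{sec:recall} (a) and (c),
\begin{equation}\label{eq:relative}
\text{the cofibre of $\gR_\alpha\to\gS$ has $\gR_\alpha$-module cells only for $b\geq\max(\lambda a,1)$.}
\end{equation}

Since $\gM$ is finite, for large $\alpha$ it is induced from a compatible system of finite $\gR_\alpha$-modules $\gM_\alpha$ with cells in the same bidegrees. By \eqref{eq:relative} and \eqref{eq:cells} we have $e_\lambda(\gM)\geq e_\lambda(\gM_\alpha)$. It is thus enough to show that $\gR_\alpha$ and $\gM_\alpha$ satisfy the hypotheses of the theorem for large $\alpha$.

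For $n<m$, the maps $\Delta_n(\gR')\to\Delta_n(\gR_\alpha)$ and $\Delta_n(\gR')\to\Delta_n(\gR)$ are surjective by Lemma \ref{lem:indec}. Choose $a_n$ elements of $\Delta_n(\gR')$ which generate $\Delta_n(\gR)$. The quotients of the $\Delta_n(\gR_\alpha)$ by these elements are finitely generated, have surjective transition maps, and have colimit zero. They therefore vanish for large $\alpha$. In particular, every critical integer less than $m$ for $\gR_\alpha$ is critical for $\gR$.

It remains to arrange \eqref{eq:certificate} for $\gM_\alpha$. Choose a real number $x$ with $j<x<\min(\mu(\gM),m)$, and put $\nu=1-\frac1x<\lambda$. Choose a real number $\kappa\leq e_\nu(\gM)$, and then an integer $s\geq1$ with $x(s+\kappa)>js+A$. The set
\[T=\{(n,d)\mid n\leq js+A,\ d<\nu n+\kappa\}\]
contains the bidegrees in \eqref{eq:certificate}, and $H_{*,*}(\gM)$ vanishes on it.

\vspace{1ex}
\noindent\textbf{Claim.} \emph{For large $\alpha$, the homology of $\gM_\alpha$ vanishes on $T$.}

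\begin{proof}[Proof of claim]
The $\gM_\alpha$ are uniformly bounded below, so only finitely many points of $T$ matter, and we may use induction on $d$. Suppose that the claim holds in degrees less than $d$ for all $\beta\geq\alpha$, and let $(n,d)\in T$. Then $\gM_\alpha$ has no homology below degree $d$ in rank $n$, so $H_{n,d}(\gM_\alpha)$ is finitely generated.

For each cell $(a,b)$ as in \eqref{eq:relative}, the point $(n-a,d-b)$ lies in $T$ and has degree less than $d$. By \eqref{eq:cells}, the cofibre of $\gM_\alpha\to\gM_\beta$ has no homology in bidegree $(n,d)$. Hence $H_{n,d}(\gM_\alpha)\to H_{n,d}(\gM_\beta)$ is surjective for all $\beta\geq\alpha$. The colimit $H_{n,d}(\gM)$ is zero, so these groups vanish for large $\beta$.
\end{proof}

\noindent\textbf{Reduction 2.} \emph{We may further assume that $\bk$ is a finitely generated ring.}
\vspace{1ex}

The ring $\bk$ is the filtered colimit of its finitely generated subrings. By induction over the cells, $\gR$ and $\gM$ are obtained by base change from an algebra $\gR_0$ and a module $\gM_0$ over such a subring $\bk_0$, with cells in the same bidegrees. The algebra $\gR_0$ is standard by Section \ref{sec:recall} (b).

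Lowest homology groups are finitely generated and commute with base change. A finitely generated module which vanishes after base change to $\bk$ already vanishes over some finitely generated subring. After enlarging $\bk_0$ finitely many times, we may therefore assume that $\gM_0$ satisfies \eqref{eq:certificate} and that $\Delta_n(\gR_0)$ is generated by $a_n$ elements for $n<m$. We may also assume that each prime $p\leq m+1$ which is a unit in $\bk$ is a unit in $\bk_0$.

Then $\gR_0$ has no new critical integers less than $m$, so $\gR_0$ and $\gM_0$ satisfy the hypotheses of the theorem. The conclusion is a connectivity statement in each rank, so it is preserved by base change to $\bk$.

\vspace{1ex}
\noindent\textbf{Reduction 3.} \emph{We may further assume that $\bk$ is a finite field.}
\vspace{1ex}

The quotient $\bF$ of a finitely generated ring $\bk$ by a maximal ideal is a finite field. The algebra $\gR\otimes_\bk\bF$ is standard, with $\Delta_n(\gR\otimes_\bk\bF)=\Delta_n\otimes_\bk\bF$, and its critical integers are critical for $\gR$. The module $\gM\otimes_\bk\bF$ satisfies \eqref{eq:certificate}, so $\mu(\gM\otimes_\bk\bF)>j$ by Proposition \ref{prop:super}. Thus the hypotheses of the theorem hold over each $\bF$, with the same $a_n$ and $c$.

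In each rank, the lowest non-zero homology group of $\gM$ is finitely generated. By Nakayama's lemma it remains non-zero over some $\bF$. The conclusion over all the fields $\bF$ therefore implies the conclusion over $\bk$.

\vspace{1ex}
After these reductions Proposition \ref{prop:field} applies, and Theorem \ref{thm:modules} is proved. \qed

\section{Application to homological stability}\label{sec:application}

\subsection{The criterion}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Write $\gM=\gR/\sigma$. If (i) holds, then the first part of Proposition \ref{prop:strict} gives $t_s>(m-1)s$, and the second part gives $\mu(\gM)>m-1$. (If $t_s=\infty$, then $\mu(\gM)=\infty$.) This is (ii). Theorem \ref{thm:modules} shows that (ii) implies (iii).

Suppose that (iii) holds. Then $H_{n,n-s}(\gM)=0$ for $n<m(s-\frac43h)$. When $s>\frac43mh$ this includes all $n\leq(m-1)s$, so (i) holds for every such $s$.

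Finally, suppose that (i) holds for $s=1$, so that $t_1\geq m$. This deduction uses no finiteness assumption. The fibre $\gX$ of the augmentation $\gM\to\bk$ then has no homology for $d<n<m$, and by Lemma \ref{lem:bar} neither does $\bk\otimes_\gR\gX$. The exact sequence
\[H_{n,n}(\bk\otimes_\gR\gM)\longrightarrow\Delta_n\longrightarrow H_{n,n-1}(\bk\otimes_\gR\gX)\]
shows that $\Delta_n=0$ for $2\leq n<m$, as $\gM$ has cells only in ranks $0$ and $1$.
\end{proof}

\subsection{Quantisation}

\begin{corollary}\label{cor:quantisation}
Let $\gR$ be standard with all $\Delta_n$ finitely generated, and let $\gM$ be a finite $\gR$-module with $\mu=\mu(\gM)<\infty$. Then $\mu$ is a critical integer, and $\gM$ has a vanishing line of slope exactly $1-\frac1\mu$.
\end{corollary}

\begin{proof}
If $\mu$ were not a critical integer, then Theorem \ref{thm:modules} would apply with $m=\lfloor\mu\rfloor+1$ and give $\mu\geq m$, which is absurd. The last claim is clear if $\mu=1$, and otherwise it is Theorem \ref{thm:modules} with $m=\mu$.
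\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
Suppose that $m=\mu(\gR/\sigma)$ is finite. It is a critical integer by Corollary \ref{cor:quantisation}, so it is odd if $\bQ\subset\bk$. Each $t_s$ is finite by Proposition \ref{prop:super}. By Proposition \ref{prop:strict}, $t_s$ is the least $n$ with $H_{n,n-s}(\gR/\sigma)\neq0$, and $t_s-1<ms$. Hence $t_s\leq ms$, and taking $s=1$ gives $m\geq2$. The lower bound on $t_s$ is Theorem \ref{thm:criterion} (iii).
\end{proof}

\subsection{Changing the coefficients}

\begin{corollary}
Let $\gR$ be standard over $\bZ$ with each $H_{n,d}(\gR)$ finitely generated, and let $\gM$ be a finite $\gR$-module. Then
\[\mu(\gM)=\min_p\mu(\gM\otimes\bF_p).\]
Moreover, for each integer $2\leq m\leq\mu(\gM\otimes\bQ)$ there is an $N \geq 1$ such that $\gM\otimes\bZ[\frac1N]$ has a vanishing line of slope $\frac{m-1}{m}$.
\end{corollary}

\begin{proof}
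We have $\mu(\gM)\leq\mu(\gM\otimes\bF_p)$ for all $p$, and these numbers are integers or infinite. If an integer $m\geq2$ is at most every $\mu(\gM\otimes\bF_p)$, then Theorem \ref{thm:modules} gives a vanishing line of slope $\frac{m-1}{m}$ for $\gM\otimes\bF_p$ which does not depend on $p$. By finite generation it is a vanishing line for $\gM$. This proves the first claim.

For the second, Proposition \ref{prop:super} shows that $\gM\otimes\bQ$ satisfies \eqref{eq:certificate} with $j=m-1$ for some $s$. The corresponding integral groups are finite and there are finitely many of them. We invert their orders and apply Proposition \ref{prop:super} and Theorem \ref{thm:modules}.
\end{proof}

\section{Examples}\label{sec:examples}

In this section we show that the results above cannot be improved in three respects. We regard commutative differential graded algebras as $E_2$-algebras.

\subsection{Example: the slopes}

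Let $\gR=\bk[\sigma,z]$ with $|z|=(m,m-1)$, where $m\geq2$ is odd or $\bk=\bF_2$. The homology of $\bk\otimes_\gR\bk$ is exterior on classes of bidegrees $(1,1)$ and $(m,m)$, so $\gR$ is standard. As $\gR/\sigma\simeq\bk[z]$, we have $t_s=ms$. Thus every slope $\frac{m-1}{m}$ occurs, and every one with $m$ odd occurs over every ring. Here $h=0$, and both bounds in Corollary \ref{cor:sharp} are attained.

\subsection{Example: the offset}

Let $w\equiv2\bmod 4$ be positive, and put $m=\frac32w+1$, which is even. Let
\[\gR=\Cobar(\bF_3[x]/(x^3)),\]
with $x$ primitive of rank $w$. This is standard, with $\Delta=\bF_3[x]/(x^3)$. As $w<m\leq2w$, we have $a_1+\dots+a_{m-1}=1$. Its homology is $\Lambda[\gamma]\otimes\bF_3[\beta]$, with $e_\lambda(\gamma)=\frac wm-1$ and $e_\lambda(\beta)=-\frac2m$.

Both cells of $\gM=\gR/\beta^{m/2}$ lie on the line $b=\lambda a$. Its homology is finite-dimensional, so $\mu(\gM)=\infty$. It contains the non-zero class $\gamma\beta^{m/2-1}$, which has
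\[e_\lambda(\gamma\beta^{m/2-1})=-\frac{2w}{m}=-\frac{4w}{3w+2}.\]
This tends to $-\frac43$ as $w$ grows. Taking tensor powers over $\bF_3$ multiplies both this number and $a_1+\dots+a_{m-1}$ by any positive integer. Hence the constant $\frac43$ in Theorem \ref{thm:modules} cannot be lowered, even at the cost of an additive constant.

We do not know the best constant for the particular module $\gR/\sigma$, but the offset must grow linearly with $h$. Indeed, for $\gR=\bk[\sigma]\otimes\Lambda[\gamma_1,\dots,\gamma_h]$ with $|\gamma_i|=(2,1)$ and $m=3$, the class $\gamma_1\cdots\gamma_h$ lies $\frac13h$ below the line $d=\frac23n$.

\subsection{Example: infinite generation}

\begin{proposition}
There is a standard $E_2$-algebra $\gR$ over $\bF_3$ with $H_{*,0}(\gR)=\bF_3[\sigma]$ such that $4<\mu(\gR/\sigma)\leq\frac92$.
\end{proposition}

\begin{proof}
Let
\[\gR=\bF_3[\sigma]\otimes\bF_3[v_i\mid i\geq1]\otimes\Lambda[w_{ij}\mid 1\leq i\leq j],\qquad\partial w_{ij}=v_iv_j,\]
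with $|v_i|=(3,2)$ and $|w_{ij}|=(6,5)$. Filter away the differential. The bar construction of the associated graded has as homology a tensor product of exterior and divided power algebras on diagonal classes, so $\gR$ is standard.

The module $\gR/\sigma$ is equivalent to the subalgebra generated by the $v_i$ and the $w_{ij}$, in which a monomial of length $s$ has $n-d=s$. The only monomials of length at least $2$ and rank less than $9$ are the boundaries $v_iv_j$. Hence $t_2\geq9$, and $\mu(\gR/\sigma)>4$ by Proposition \ref{prop:strict}.

For the upper bound, consider the direct summand spanned by the monomials in which each index $1,\dots,3l+1$ occurs exactly once and no other index occurs. These monomials correspond to matchings in the complete graph on $3l+1$ vertices. The summand is the augmented chain complex of the matching complex $M_{3l+1}$, placed in rank $9l+3$.

Bouc \cite{Bouc} proved that $\tilde H_{l-1}(M_{3l+1};\bZ)\cong\bZ/3$ for $l\geq2$; see also \cite[Theorem 1.3]{SW}. This gives a non-zero class with $\bF_3$-coefficients, represented by matchings with $l$ edges and so by monomials of length $2l+1$. Thus $t_{2l+1}\leq9l+3$, and $\mu(\gR/\sigma)\leq\frac92$ by Proposition \ref{prop:super}.
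\end{proof}

For this algebra, conditions (i) and (ii) of Theorem \ref{thm:criterion} hold with $m=5$, but there is no vanishing line of slope $\frac45$ with any offset. Its optimal slope is not of the form $\frac{m-1}{m}$. The finite generation hypothesis therefore cannot be dropped from Theorem \ref{thm:criterion}, Corollary \ref{cor:sharp}, or Theorem \ref{thm:modules}.

\end{document}
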